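\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}{Definition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\D}{\mathfrak{D}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Xs}{\mathcal{X}^*}
\newcommand{\Po}{\mathcal{P}}
\newcommand{\Fd}{\mathcal{F}}
\newcommand{\SL}{\mathrm{SL}_2}
\newcommand{\Div}{\operatorname{div}}

\begin{document}
\title{Product Expansions and Exact Singular Moduli\\ of Shimura Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Errthum identified the coordinate maps of the Shimura curves of discriminants $6$ and $10$ with Borcherds forms and deduced the absolute values of the norms of their singular moduli. This paper determines the singular moduli themselves, for every quaternion discriminant. We show that a Borcherds form has an infinite product expansion about each CM point, whether or not there are cusps. The product converges on the whole symmetric domain. Its exponents are the Fourier coefficients of the input form, and its factors are entire functions that depend only on a binary lattice and have algebraic Taylor coefficients up to a period. It follows that the coordinates of a CM point of any conductor, on a curve of any genus, are rational expressions in finite sums of algebraic numbers. For a coordinate map normalized at rational CM points, we also obtain the minimal polynomials of all singular moduli.
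\end{abstract}

\section{Introduction}

The values of the $j$-function at the complex multiplication (CM) points of a given discriminant are the roots of a Hilbert class polynomial. Gross and Zagier \cite{GZ} factored the constant term of this polynomial. Borcherds \cite{B95} described all of its coefficients, by writing its value at $j(\tau)$ as an infinite product in $q=e^{2\pi i\tau}$. The exponents are Fourier coefficients of a form of weight $\frac12$.

Let $\Xs_D$ be the Shimura curve attached to the normalizer of a maximal order in the indefinite quaternion algebra of discriminant $D>1$. It has no cusps, so there is no product in $q$. The result of Gross and Zagier does have an analogue. Errthum \cite{Err} proved that the coordinate maps $t_6$ and $t_{10}$ of Elkies \cite{Elk} are Borcherds forms. Using Schofer's formula \cite{Sch}, he then computed the absolute values of the norms of their values at CM points.

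Guo and Yang \cite{GY} extended this method to all hyperelliptic Shimura curves. Closed formulas for norms were conjectured by Giampietro and Darmon \cite{GD}, proved and generalized by Daas \cite{Da1,Da2}, and approached by archimedean methods in \cite{CN}. Norms determine the minimal polynomial of a singular modulus only in a bounded range of discriminants by the method of \cite{Err2}. Ehlen \cite{Ehl} expressed the absolute value of a Borcherds form at a single CM point through harmonic Maass forms of weight one. The values can also be approximated numerically \cite{Voi}.

In this paper we supply the missing product and use it to give exact formulas. Let $F$ be a vector-valued form with coefficients $c_\eta(m)$, and let $\Psi(F)$ be its Borcherds form on a Shimura curve. A CM point cuts out of the ternary lattice a positive line $L_+$ and a negative plane $L_-$. In the disc coordinate $w$ centered at that point, we prove that
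\begin{equation}\label{intro}
\Psi(F)^2=Cw^{a}\prod_{m\in\Q}\ \prod_{x\in L_+^\vee}\ \prod_{\mu\in L_-^\vee/L_-}\ \prod_\pm
E_{x^2-m,\mu}\big((x\pm\sqrt m)w\big)^{c_{x+\mu}(-m)}
\end{equation}
on the whole disc $|w|<1$. The $E_{n,\mu}(T)$ are entire functions depending only on $L_-$. They are power series in $\varpi T$ with algebraic coefficients, where $\varpi$ is a CM period. Theorem \ref{Product} gives such a product for every even lattice of signature $(b,2)$. The formulas of Schofer, Errthum and Ehlen concern the number $|C|$.

The $j$th Taylor coefficient of the logarithm of (\ref{intro}) is governed by a finite sum $S_j(F,P)$ of algebraic numbers, where $P$ is the center. For every $D$, Theorem \ref{MainAll} gives forms $F_0,\dots,F_r$, independent of $P$, such that
$$\big(S_1(F_0,P):\dots:S_1(F_r,P)\big)$$
is the image of $P$ in a fixed birational model of $\Xs_D$ over $\Q$. Finitely many CM points are exceptions, and they are handled by the higher $S_j$. For coordinate maps such as $t_6$ and $t_{10}$, Theorem \ref{MainZero} writes each singular modulus as a quotient of two of these sums. It also gives the minimal polynomial, with no restriction on the size or the conductor of the discriminant. No absolute values occur. For example, a computation by hand in Section \ref{Ex} gives
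$$t_6(\Po_{-40})=-\frac{3^7}{5^3}.$$

Several of the ideas come from earlier work. Splitting the theta kernel at a CM point is the method of \cite{Sch,BY,Ehl}. Rankin--Cohen brackets appear in related restrictions of theta lifts in \cite{BEY,Wil}, and binary theta series of higher weight appear in the traces of $1/j$ in \cite{AS}. The algebraicity in Section \ref{Alg} is essentially that of Bruinier, Ono and Rhoades \cite{BOR} and of Ehlen, Li and Schwagenscheidt \cite{ELS}. Our proof is a variant of the latter. The product expansions of \cite{B98,Kud} are attached to cusps.

Two limitations should be noted. Unlike the constants in Schofer's formula, those in $S_j$ are not given here by local factors. They are computed from CM values of classical modular forms. Also, our input forms have rational coefficients, so it is in general a power of a coordinate map that we identify with a Borcherds form.

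\section{Shimura Curves}

\subsection{CM Points}

Let $B$ be an indefinite rational quaternion algebra of discriminant $D>1$, and let $\Oh$ be a maximal order. The elements of positive norm that normalize $\Oh$ give a Fuchsian group $\Gamma^*$, which is contained in no larger Fuchsian group \cite{Bor}. We give $\Xs_D=\Gamma^*\backslash\h$ its canonical model over $\Q$.

Let $V\subset B$ be the space of elements of trace zero, with the reduced norm $Q$ as its quadratic form. Its signature is $(1,2)$. A vector $y\in V$ with $Q(y)>0$ fixes one point $z_y\in\h$. This is a CM point, and its discriminant is that of the order $\Oh\cap\Q(y)$. This order is maximal at each $p\mid D$, because $\Oh_p$ contains all integral elements of $B_p$.

Let $Z(\Delta)$ be the set of CM points of discriminant $\Delta$ on $\Xs_D$, and let $\widetilde Z(\Delta)$ be its preimage in $\h$. We regard both as reduced divisors. By Shimura reciprocity, $Z(\Delta)$ is empty or a single Galois orbit (see the appendix of \cite{GR}). The stabilizer of $z_y$ consists of the classes in $\Q(y)^\times/\Q^\times$ that lie in $\Q_p^\times\Oh_p^\times$ for all $p\nmid D$. Its order $e(\Delta)$ therefore depends only on $\Delta$, and $Z(\Delta)$ pulls back to $e(\Delta)\widetilde Z(\Delta)$.

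\subsection{The Trace-Zero Lattice}

Put $L=\Oh\cap V$. Since $\Oh$ has an element of trace $1$, the set
$$\eta_\Delta=\{y\in V\mid \Delta/2+y\in\Oh\}$$
is a coset in $L^\vee/L$ for every integer $\Delta$. It is $0$ for even $\Delta$ and $\eta_1$ for odd $\Delta$. For a negative discriminant $\Delta$, let $\mathcal D(\Delta)$ be the sum of the points $z_y$ over all $y\in\eta_\Delta$ with $Q(y)=|\Delta|/4$.

\begin{lemma}\label{Span}
The divisors $\mathcal D(\Delta)$ and the divisors $\widetilde Z(\Delta)$ have the same span over $\Q$. If $p\mid D$, then $\mathcal D(p^2\Delta)=\mathcal D(\Delta)$.
\end{lemma}
\begin{proof}
If $Q(y)=|\Delta|/4$, then $\Delta/2+y$ generates the order of discriminant $\Delta$. Hence $\mathcal D(\Delta)=2\sum_{f\ge1}\widetilde Z(\Delta/f^2)$. The first claim follows by inversion, and the second from maximality at $p$.
\end{proof}

\begin{lemma}\label{Split}
The group $L^\vee/L$ is the orthogonal sum of $\{0,\eta_1\}$, where $Q(\eta_1)\equiv-\frac14 \pmod\Z$, and a group isometric to $\Oh^\vee/\Oh$.
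\end{lemma}
\begin{proof}
For $y\in\eta_1$, the norm $\frac14+Q(y)$ of $\frac12+y$ is an integer. So $\{0,\eta_1\}$ is nondegenerate and splits off. The lattice $\Oh$ is obtained from $\Z\oplus L$ by adjoining $\frac12+y$. This identifies $\Oh^\vee/\Oh$ with the orthogonal complement of $\eta_1$.
\end{proof}

\section{Borcherds Forms}

In this section and the next two, $L$ is any even lattice of signature $(b,2)$ with $b\ge1$. We put $V=L\otimes\Q$ and $(y,y)=2Q(y)$.

\subsection{The Theta Lift}

Let $\rho_L$ be the Weil representation attached in \cite{B98} to $(L,-Q)$. An \emph{input form} is a weakly holomorphic form
$$F=\sum_{\eta\in L^\vee/L}F_\eta e_\eta,\qquad F_\eta=\sum_{m\ge-m_0}c_\eta(m)q^m,$$
of weight $1-\frac b2$ and type $\rho_L$. Its coefficients are $O(e^{C\sqrt{|m|}})$. For $y\in V$ we put $F_y=F_{y+L}$ if $y\in L^\vee$ and $F_y=0$ otherwise, and likewise for $c_y(m)$. Spaces of cusp forms and of weakly holomorphic forms for Weil representations have bases with integer coefficients \cite{McG}.

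Fix one component of the cone of $Z\in V\otimes\C$ with $(Z,Z)=0$ and $(Z,\overline Z)<0$. Write $\tau=u+iv$, and let $\Fd_T$ be the standard fundamental domain for $\SL(\Z)$ cut off at $v=T$. Put $R(y)=|(y,Z)|^2/|(Z,\overline Z)|$. The regularized theta lift of $F$ is
\begin{equation}\label{Phi}
\Phi=\int_{\Fd_1}\sum_{y}F_y(\tau)q^{Q(y)}e^{-4\pi vR(y)}\frac{du\,dv}{v}
+\sum_{y\ne0}c_y(-Q(y))\int_1^\infty e^{-4\pi vR(y)}\frac{dv}v.
\end{equation}

\begin{theorem}[Theorem 13.3 of \cite{B98}, Theorem A of \cite{HM}]\label{Borch}
Suppose $F$ has integer coefficients. There is a meromorphic function $\Psi_F=\Psi(F)^2$ on the cone, homogeneous of degree $-c_0(0)$, with the following properties.
\begin{enumerate}
\item[1)] Its divisor is $\sum_{Q(y)>0}c_y(-Q(y))\,y^\perp$.
\item[2)] $\Phi+\log|\Psi_F|^2+c_0(0)\log|(Z,\overline Z)|$ is constant.
\item[3)] Some power of $\Psi_F$ is invariant under a congruence subgroup, and is a rational section of a line bundle of modular forms on the quotient variety.
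\end{enumerate}
\end{theorem}

If $F$ has rational coefficients, then $\Div\Psi_F$ and $d\log\Psi_F$ are defined by linearity.

\subsection{Coordinates at a CM Point}

In this generality, a CM point is given by a rational negative definite plane $U\subset V$. Put $L_-=L\cap U$ and $L_+=L\cap U^\perp$. Identify $U\otimes\R$ with $\C$ so that $Q(\lambda)=-|\lambda|^2$ and $U=\lambda_0k$. Here $\lambda_0$ is algebraic, and $k=\Q(\tau_0)$ is imaginary quadratic with $\tau_0\in\h$. With $\eta(\tau)$ the Dedekind function, set
$$\varpi=\pi\,\eta(\tau_0)^4.$$

Write real vectors as $y=x+\lambda$ with $x\perp U$. Let $Z_0$ be the complex vector such that $(y,Z_0)=\lambda$. It is isotropic, and $(Z_0,\overline{Z_0})=-1$. After conjugating the identification if necessary, $Z_0$ lies in the chosen component. For $w\in U^\perp\otimes\C$, the vector $Z(w)=Z_0-w+Q(w)\overline{Z_0}$ is isotropic and satisfies
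\begin{equation}\label{pair}
(y,Z(w))=\lambda-(x,w)+\overline\lambda Q(w),\qquad
-(Z(w),\overline{Z(w)})=1-(w,\overline w)+|Q(w)|^2.
\end{equation}
Let $\D$ be the component containing $0$ of the set where the last expression is positive. This is the usual bounded model of the whole symmetric domain.

For $n\in\Q$, let $\alpha$ and $\beta$ denote the roots of
\begin{equation}\label{roots}
T^2-(x,w)T+nQ(w).
\end{equation}
They depend on $x$, $n$ and $w$.

\subsection{Borcherds Forms Near a CM Point}

For $j\ge1$, let $W_j$ be the space of weakly holomorphic forms $G=\sum a_\mu(n)q^ne_\mu$ of weight $j+1$ and type $\rho_{L_-}$. Throughout, $\mu\in L_-^\vee/L_-$ and $n\in\Z-Q(\mu)$. The space $W_j$ contains the cusp form
$$\theta_j=\sum_{\lambda\in L_-^\vee}\lambda^jq^{|\lambda|^2}e_{\lambda+L_-}.$$
Put $I_j=(j-1)!/(4\pi)^j$, and define
$$\langle G,\theta_j\rangle=\lim_{T\to\infty}\int_{\Fd_T}\sum_\mu G_\mu\overline{\theta_{j,\mu}}\,v^{j-1}du\,dv,\qquad
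\ell_j(G)=\frac{\langle G,\theta_j\rangle}{I_j}.$$

\begin{prop}\label{Taylor}
Let $F$ be an input form with integer coefficients. Then
$$G_j(F,w)=\sum_{n,\mu}\ \sum_{x\in L_+^\vee}c_{x+\mu}(n-Q(x))\,(\alpha^j+\beta^j)\,q^ne_\mu$$
lies in $W_j$. There is a constant $C\ne0$ such that, for $w$ near $0$,
$$\Psi_F(Z(w))=C\prod_{0\ne x\in L_+^\vee}(x,w)^{c_x(-Q(x))}\cdot
\exp\Big(-\sum_{j\ge1}\frac{\ell_j(G_j(F,w))}{j}\Big).$$
\end{prop}

\begin{proof}
The product over $x$ is finite. Let $\Psi^\circ(w)$ be the quotient of $\Psi_F(Z(w))$ by it. By Theorem \ref{Borch}, $\Psi^\circ$ is holomorphic and nonzero at $0$. Put
$$\Phi^\circ=\Phi+\sum_{x\ne0}c_x(-Q(x))\log R(x).$$

We first replace $\overline w$ by an independent variable $w'$, so that
$$R(y)=\frac{(\lambda-(x,w)+\overline\lambda Q(w))\,(\overline\lambda-(x,w')+\lambda Q(w'))}{1-(w,w')+Q(w)Q(w')}.$$
Given $\epsilon>0$, we have $|R(y)-|\lambda|^2|\le\epsilon(Q(x)+|\lambda|^2)$ for small $w$ and $w'$. So the first integral in (\ref{Phi}) is holomorphic in $(w,w')$. The nonzero terms of the second sum have $Q(x)\le|\lambda|^2+m_0$. Those with $\lambda\ne0$ have $\operatorname{Re}R(y)\ge|\lambda|^2/2$ and coefficients $O(e^{C|\lambda|})$, so their sum converges uniformly. For the finitely many terms with $\lambda=0$, note that $\log R+\int_1^\infty e^{-4\pi vR}dv/v$ is an entire function of $R$. Thus $\Phi^\circ$ is holomorphic in $(w,w')$ near the origin.

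Part 2) of Theorem \ref{Borch} holds for $w'=\overline w$, and hence for all small $(w,w')$. At $w'=0$ it says that $\Phi^\circ(w,0)+\log\Psi^\circ(w)$ is constant. It remains to show that the part of degree $j$ of $\Phi^\circ(w,0)$ is $\ell_j(G_j(F,w))/j$.

At $w'=0$ the terms with $\lambda=0$ have $R=0$, so they do not depend on $w$. For every $y$ we have
$$q^{Q(y)}e^{-4\pi vR(y)}=q^{Q(x)}\,\overline{q^{|\lambda|^2}}\,\sum_{j\ge0}(4\pi v\overline\lambda)^jh_j(x),$$
where, with $Y=1/(4\pi v)$,
$$h_j(x)=\sum_{0\le r\le j/2}\frac{(x,w)^{j-2r}\,(-YQ(w))^r}{(j-2r)!\,r!}.$$
The part of degree $j$ is therefore $(4\pi)^j\langle\widetilde G,\theta_j\rangle$, where
$$\widetilde G=\sum_\mu\sum_{x\in L_+^\vee}F_{x+\mu}\,h_j(x)q^{Q(x)}e_\mu.$$
The functions $F_{x+\mu}$ are the components of a form of type $\rho_{L_+}\otimes\rho_{L_-}$ \cite[Lemma 3.1]{BY}. The series $\sum_x h_j(x)q^{Q(x)}e_x$ is the theta series attached to the polynomial $(x,w)^j/j!$ in \cite[Theorem 4.1]{B98}. It has weight $\frac b2+j$ and type dual to $\rho_{L_+}$. Hence $\widetilde G$ transforms with weight $j+1$ and type $\rho_{L_-}$.

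Now $\widetilde G$ is a polynomial in $Y$ of some degree $r\le j/2$. Its leading coefficient $g$ is weakly holomorphic of weight $j+1-2r\ge1$. Let $\delta_s=\frac1{2\pi i}\frac\partial{\partial\tau}-sY$ be the raising operator in weight $s$. Since the weight of $g$ is positive, the coefficient of $Y^r$ in $\delta_{j-1}\cdots\delta_{j+1-2r}\,g$ is a nonzero multiple of $g$. By induction on $r$,
$$\widetilde G=G+\delta_{j-1}K,$$
where $G\in W_j$, and $K$ has weight $j-1$ and degree at most $j/2-1$ in $Y$.

We have $\langle\delta_{j-1}K,\theta_j\rangle=0$ by Stokes' theorem. Indeed, the integrand is a multiple of the differential of the invariant form $v^{j-1}\sum K_\mu\overline{\theta_{j,\mu}}\,d\overline\tau$. The boundary integral at height $T$ involves only exponents $n>0$, so it decays exponentially.

To identify $G$, make the substitution $Y^rq^n\mapsto\frac{(j-r-1)!}{(j-1)!}n^rq^n$. It fixes $G$ and annihilates
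$$\delta_{j-1}(Y^{r-1}q^n)=\big(nY^{r-1}-(j-r)Y^r\big)q^n,$$
so it sends $\widetilde G$ to $G$. Waring's formula
$$\alpha^j+\beta^j=\sum_{0\le r\le j/2}\frac{j\,(j-r-1)!}{(j-2r)!\,r!}(\alpha+\beta)^{j-2r}(-\alpha\beta)^r$$
now shows that $G=G_j(F,w)/j!$. Both assertions follow.
\end{proof}

\section{The Constants $\kappa_j(n,\mu)$}

\subsection{Algebraicity}\label{Alg}

The functional $\ell_j$ depends only on $L_-$. It can therefore be evaluated by placing $L_-$ in a lattice that has cusps. We need one classical fact, which is due to Shimura. (The meromorphic case follows from the holomorphic one by taking quotients.)

\begin{prop}[Sections 5.1 and 6.3 of \cite{Zag}]\label{Classical}
Let $\psi$ be a meromorphic modular form of weight $l$ on a congruence subgroup of $\SL(\Z)$, with algebraic Fourier coefficients. Then
$$(1-s)^{-l}\,\psi\Big(\frac{\tau_0-\overline{\tau_0}s}{1-s}\Big)\in\eta(\tau_0)^{2l}\,\Qb((\varpi s)).$$
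\end{prop}

\begin{prop}[Compare \cite{ELS}]\label{Algebraic}
If $G\in W_j$ has algebraic coefficients, then $\ell_j(G)\in\varpi^j\,\Qb$.
\end{prop}

\begin{proof}
Let $\Lambda_M$ be the lattice $ML_-\subset\C$ with the positive form $|x|^2$. For $\nu\in\Lambda_M^\vee/\Lambda_M$, put $\vartheta_\nu=\sum_{x\in\nu}x^jq^{|x|^2}$. We claim that for some $M$ the $\vartheta_\nu$ have no common zero in $\h$.

As $M$ runs through the factorials, the sets of common zeros decrease. Each is either $\h$ or a finite union of $\SL(\Z)$-orbits. Their intersection is empty, since for $0\ne x_0\in L_-$ the series $\vartheta_{x_0+\Lambda_M}$ tends to $x_0^jq^{|x_0|^2}$. This proves the claim.

Fix such an $M$. The Nullstellensatz on an affine modular curve gives weakly holomorphic forms $H_\nu$ of weight $-j-1$ with $\sum H_\nu\vartheta_\nu=1$. After averaging over $\SL(\Z)$, the form $H=\sum H_\nu e_\nu$ has type $\rho_{\Lambda_M}$. The condition on $H$ is linear over $\Qb$, so we may take its coefficients to be algebraic.

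Then $H\otimes G$ is an input form for the lattice $\Lambda_M\oplus L_-$ of signature $(2,2)$. Let $w_0$ be the isotropic vector with $(x,w_0)=x$. For $w=w_0$ the roots of (\ref{roots}) are $x$ and $0$, so $G_j(H\otimes G,w_0)=G$. By linearity, it suffices to prove that $\ell_j(G_j(F,w_0))\in\varpi^j\Qb$ for each input form $F$ on this lattice with integer coefficients.

Write rational vectors as
$$x=\lambda_0(y_1\overline{\tau_0}+y_2),\qquad\lambda=\lambda_0(y_1\tau_0+y_2),\qquad y_1,y_2\in k.$$
Then $|x|^2-|\lambda|^2$ is a constant multiple of $y_1\overline{y_2}-\overline{y_1}y_2$, so $\SL(\Q)$ acts on $(y_1,y_2)$ by isometries. For $z\in\h$, let $Z_z$ represent the linear form $\lambda_0(y_1z+y_2)$, and put $\psi(z)=\Psi_F(Z_z)$. This line lies in no divisor $y^\perp$, and it meets such divisors only at points of $k$.

By Theorem \ref{Borch}, a power of $\psi$ is a meromorphic modular form on a congruence subgroup. Its divisor is supported on CM points and cusps, which are algebraic points of the modular curve. Dividing by a power of $\eta^{24}$, we see that a power of $\psi$ is a constant multiple of a form with algebraic Fourier coefficients.

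Finally, $Z(sw_0)=(1-s)Z_z$ for $z=(\tau_0-\overline{\tau_0}s)/(1-s)$. Thus
$$\Psi_F(Z(sw_0))=(1-s)^{-c_0(0)}\psi(z).$$
Comparing the logarithmic derivatives given by Propositions \ref{Taylor} and \ref{Classical} completes the proof.
\end{proof}

The proof also computes $\ell_j(G)/\varpi^j$. The form $H$ is found by linear algebra. The divisor of $\psi$ is given by Theorem \ref{Borch} and, at the cusps, by the product in \cite[Theorem 13.3]{B98}. This determines the classical form $\psi$ up to a constant.

\subsection{Estimates}

For $n>0$, let $\sigma_j(n,\mu)$ be the sum of $\lambda^{-j}$ over the $\lambda\in\mu$ with $|\lambda|^2=n$. For $n\le0$, put $\sigma_j(n,\mu)=0$. Define
$$\gamma_j(n)=\int_0^2e^{-4\pi nv}v^{j-1}dv,\qquad\|G\|^2=\sum_\mu\sum_{n\le j}|a_\mu(n)|^2\gamma_j(n).$$
Fix $A$ such that, for every $j\ge1$, at most $Aj/4$ vectors of $L_-^\vee$ have $|\lambda|^2\le j$.

\begin{lemma}\label{Bound}
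For every $G\in W_j$,
$$\Big|\ell_j(G)-\sum_\mu\sum_{n\le j}\sigma_j(n,\mu)a_\mu(n)\Big|\le Aj\,I_j^{-1/2}\,\|G\|.$$
\end{lemma}

\begin{proof}
Write $f_n(v)=e^{-4\pi nv}v^{j-1}$, and put
$$J(G)^2=\int_{\Fd_2}|G|^2v^{j-1}du\,dv,\qquad K(G)^2=\sum_\mu\sum_{n>j}|a_\mu(n)|^2\int_{\sqrt3/2}^\infty f_n.$$
If $n>j$ and $v\ge\frac12$, then $f_n'/f_n\le-4\pi$. Since $e^{-2\pi(\sqrt3-1)}<\frac17$, it follows that $\int_{\sqrt3/2}^\infty f_n\le\frac16\int_{1/2}^2f_n$.

Each point of the box $|u|\le\frac12$, $\frac12\le v\le2$ is equivalent to a point of $\Fd_2$. Almost every $\tau\in\Fd_2$ has at most three equivalents in the box, because $|c\tau+d|^2\le2v$ forces either $c=0$, or $c=\pm1$ and $|cu+d|\le1$. Parseval's identity on the box therefore gives $K(G)^2\le\frac12J(G)^2$. On the strip $\frac{\sqrt3}2\le v\le2$ it gives $J(G)^2\le\|G\|^2+K(G)^2$. Hence
$$J(G)\le\sqrt2\,\|G\|,\qquad K(G)\le\|G\|.$$

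Let $b_\mu(n)$ be the coefficients of $\theta_j$. Then
$$\langle G,\theta_j\rangle=\int_{\Fd_2}\sum_\mu G_\mu\overline{\theta_{j,\mu}}\,v^{j-1}du\,dv+\sum_\mu\sum_{n>0}a_\mu(n)\overline{b_\mu(n)}\int_2^\infty f_n.$$
For $0<n\le j$, the last integral is $I_jn^{-j}-\gamma_j(n)$, and $\overline{b_\mu(n)}\,n^{-j}=\sigma_j(n,\mu)$. By the Cauchy--Schwarz inequality, $I_j$ times the quantity to be bounded is at most
$$J(G)J(\theta_j)+K(G)K(\theta_j)+\|G\|\,\|\theta_j\|\le4\|G\|\,\|\theta_j\|.$$
Finally, $\gamma_j(n)\le I_jn^{-j}$ for $n>0$, and so $\|\theta_j\|\le I_j^{1/2}Aj/4$.
\end{proof}

\begin{prop}\label{Kappa}
There are algebraic numbers $\kappa_j(n,\mu)$, equal to $0$ for $n>j$, such that
\begin{equation}\label{represent}
\ell_j(G)=\varpi^j\sum_{n,\mu}\kappa_j(n,\mu)\,a_\mu(n)\qquad\text{for all }G\in W_j,
\end{equation}
and
\begin{equation}\label{close}
|\varpi^j\kappa_j(n,\mu)-\sigma_j(n,\mu)|\le2Aj\sqrt{\gamma_j(n)/I_j}\qquad\text{for }|n|\le j.
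\end{equation}
\end{prop}

\begin{proof}
Let $W_j'\subset W_j$ consist of the forms with $a_\mu(n)=0$ for $n<-j$. Restricted to $W_j'$, condition (\ref{represent}) is a linear system in the finitely many unknowns with $|n|\le j$. By Lemma \ref{Bound} and the Riesz representation theorem, it has a complex solution with
$$\sum_{\mu}\sum_{|n|\le j}\frac{|\varpi^j\kappa_j(n,\mu)-\sigma_j(n,\mu)|^2}{\gamma_j(n)}\le\frac{A^2j^2}{I_j}.$$
By Proposition \ref{Algebraic}, the system is defined over $\Qb$. Its algebraic solutions are thus dense among its complex ones, and one of them satisfies (\ref{close}).

For this solution, consider the functional
$$G\mapsto\varpi^{-j}\ell_j(G)-\sum_\mu\sum_{|n|\le j}\kappa_j(n,\mu)a_\mu(n).$$
It is defined over $\Qb$ and vanishes on $W_j'$. It is therefore a $\Qb$-linear function of the coefficients with $n<-j$. This supplies the remaining constants.
\end{proof}

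We fix such constants for each $L_-$. In the language of \cite{BF,ELS}, the series $\sum\kappa_j(n,\mu)q^{-n}e_\mu$ plays the role of a mock modular form of weight $1-j$ with shadow $\theta_j$.

\section{The Product Expansion}

\subsection{Arbitrary Signature}

\begin{defn}
For each pair $(n,\mu)$, set
$$E_{n,\mu}(T)=\exp\Big(-\sum_{j\ge1}\kappa_j(n,\mu)\frac{(\varpi T)^j}{j}\Big)\in\Qb[[\varpi T]].$$
\end{defn}

\begin{theorem}\label{Product}
Each $E_{n,\mu}$ is an entire function. Its zeros are simple, and they are the nonzero $\lambda\in\mu$ with $|\lambda|^2=n$. For every input form $F$ with integer coefficients,
$$\Psi_F(Z(w))=C\prod_{0\ne x\in L_+^\vee}(x,w)^{c_x(-Q(x))}\ \prod_{n,\mu}\ \prod_{x\in L_+^\vee}\big(E_{n,\mu}(\alpha)E_{n,\mu}(\beta)\big)^{c_{x+\mu}(n-Q(x))}$$
on all of $\D$, where $C\ne0$ and $\alpha,\beta$ are the roots of (\ref{roots}). On each compact subset of $\D$, the product converges absolutely and uniformly once finitely many factors are removed.
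\end{theorem}

\begin{proof}
For fixed $n$ we have $\gamma_j(n)\le2^je^{8\pi|n|}$. So the $j$th root of the right side of (\ref{close}) tends to $0$. Hence $E_{n,\mu}$ is the product of $\prod_\lambda(1-T/\lambda)$ and the exponential of an entire function. By symmetry, $E_{n,\mu}(\alpha)E_{n,\mu}(\beta)$ is entire in $w$.

For $n>0$, inequality (\ref{close}) gives $|\varpi^j\kappa_j(n,\mu)|\le3Aj\,n^{-j/2}$. Moreover $\kappa_j(n,\mu)=0$ for $j<n$. So if $\varrho<1$ and $|T|\le\varrho\sqrt n$, then
\begin{equation}\label{decay}
\sum_{j\ge1}\Big|\kappa_j(n,\mu)\frac{(\varpi T)^j}j\Big|\le\frac{3A\varrho^n}{1-\varrho}.
\end{equation}

Let $w\in\D$, and let $x\in U^\perp\otimes\R$ satisfy $Q(x)\le1$. Suppose that $T^2-(x,w)T+Q(w)$ had a root $\lambda$ with $|\lambda|=1$. By (\ref{pair}), the nonzero vector $x+\lambda$ would be orthogonal to the negative plane defined by $Z(w)$. It would then have positive norm, whereas $Q(x+\lambda)=Q(x)-1\le0$. Both roots vanish at $w=0$, and $\D$ is connected. So both roots always lie in the open unit disc.

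Now let $w$ range over a compact subset of $\D$. By compactness, there are $\varrho<1$ and $\epsilon>0$ such that the roots have absolute value at most $\varrho$ whenever $Q(x)\le1+\epsilon$. A factor with nonzero exponent has $Q(x)\le n+m_0$. Applying the last statement to $x/\sqrt n$ gives $|\alpha|,|\beta|\le\varrho\sqrt n$ for all large $n$. The absolute values of the exponents belonging to a given $n$ have sum $O(e^{C\sqrt n})$. The convergence now follows from (\ref{decay}).

For $w$ near $0$, the same estimate shows that the logarithm of the product over $n,\mu,x$ is an absolutely convergent series in $n,\mu,x,j$. By (\ref{represent}), the terms with a given $j$ add up to $-\ell_j(G_j(F,w))/j$. So the identity holds near $0$ by Proposition \ref{Taylor}, and on $\D$ by analytic continuation.
\end{proof}

\subsection{Signature $(1,2)$}

Let $b=1$, and identify $U^\perp\otimes\R$ with $\R$ so that $Q(x)=x^2$. Then $\D$ is the unit disc. With $m=x^2-n$, the roots of (\ref{roots}) are $(x\pm\sqrt m)w$. Theorem \ref{Product} becomes (\ref{intro}).

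\begin{defn}
Let $P$ be the CM point given by $U$, and let $F$ have rational coefficients. Put $S_0(F,P)=-\sum_{x\ne0}c_x(-x^2)$ and, for $j\ge1$,
$$S_j(F,P)=\sum_{m\in\Q}\ \sum_{x\in L_+^\vee}\ \sum_\mu c_{x+\mu}(-m)\big((x+\sqrt m)^j+(x-\sqrt m)^j\big)\,\kappa_j(x^2-m,\mu).$$
Set $\xi=\varpi w$ and $S(F,P)=\sum_{j\ge0}S_j(F,P)\,\xi^j$.
\end{defn}

Only terms with $-j\le m\le m_0$ and $x^2\le m+j$ contribute, so $S_j(F,P)$ is a finite sum of algebraic numbers. For $j\ge1$ it equals $\varpi^{-j}\ell_j(G_j(F,1))$. Any constants that satisfy (\ref{represent}) may therefore be used to evaluate it. Taking the logarithmic derivative of the product gives the following.

\begin{cor}\label{dlog}
At every CM point $P$, we have $d\log\Psi_F=-S(F,P)\,d\xi/\xi$.
\end{cor}

\section{Input Forms}

We return to $L=\Oh\cap V$. From now on, input forms have rational coefficients. For a cusp form $g$ of weight $\frac32$ and type dual to $\rho_L$, let $a_g(\Delta)$ be the coefficient of $q^{|\Delta|/4}e_{\eta_\Delta}$. Let $\mathcal S$ be the finite-dimensional $\Q$-space of the functions $a_g$, for $g$ with rational coefficients.

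\begin{prop}[Theorem 3.1 of \cite{B99}]\label{Serre}
Let $c(\Delta)$ be rational numbers, almost all zero. If $\sum c(\Delta)a(\Delta)=0$ for all $a\in\mathcal S$, then there is an input form $F$ whose terms of negative exponent are $\sum c(\Delta)q^{\Delta/4}e_{\eta_\Delta}$. For this form, $\Div\Psi_F=\sum c(\Delta)\mathcal D(\Delta)$.
\end{prop}

Call $F$ \emph{balanced} if $\Div\Psi_F$ is the pullback of a combination of the $Z(\Delta)$ of degree $0$. Then $\Psi_F$ has weight $0$, since on a compact curve the weight of a modular form is proportional to the degree of its divisor. Each element of $\Gamma^*$ multiplies $\Psi_F$ by a constant, which is a root of unity by Theorem \ref{Borch}. So a power of $\Psi_F$ is a function on $\Xs_D$ whose divisor is defined over $\Q$. Therefore $\omega_F=d\log\Psi_F$ is a differential on $\Xs_D$ defined over $\Q$. Its poles are the points of that divisor.

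\subsection{Genus Zero}

The next theorem extends the constructions of \cite{Err,GY}, up to a rational multiple, to every $\Xs_D$ of genus $0$.

\begin{theorem}\label{InputZero}
Suppose $\Xs_D$ has genus $0$. For each $\Delta$ there is an input form $F_\Delta$ such that $\Div\Psi_{F_\Delta}$ is the pullback of $Z(\Delta)$. If a function $\phi$ has divisor $\sum n_\Delta Z(\Delta)$, then $d\log\phi=\omega_F$ for $F=\sum n_\Delta F_\Delta$.
\end{theorem}

\begin{proof}
The second claim follows from the first. For the first, it suffices to show that $a\in\mathcal S$ is zero if
\begin{equation}\label{Up}
a(p^2\Delta)=a(\Delta)\qquad\text{for all $\Delta$ and all $p\mid D$.}
\end{equation}
Indeed, the functionals $a\mapsto a(p^2\Delta)-a(\Delta)$ then span the dual of $\mathcal S$. By Lemma \ref{Span}, any combination of the $\mathcal D(\Delta)$ can then be rewritten so that Proposition \ref{Serre} applies.

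So let $a=a_g$ satisfy (\ref{Up}). The lattice $\Oh$ has signature $(2,2)$, level $D$ and discriminant $D^2$. Hence $\Gamma_0(D)$ fixes $e_0$ in its Weil representation. By Lemma \ref{Split}, the pair $(g_0,g_{\eta_1})$ transforms under $\Gamma_0(D)$ like the theta components of a Jacobi form of weight $2$ and index $1$. Thus
$$g_0(4\tau)+g_{\eta_1}(4\tau)=\sum_\Delta a(\Delta)q^{|\Delta|}$$
is a cusp form of weight $\frac32$ in the plus space for $\Gamma_0(4D)$. As $D$ is squarefree, there are no unary theta series of this weight and level.

For a fundamental discriminant $\Delta_0<0$, consider the Shimura lift
$$\sum_{n\ge1}\ \sum_{d\mid n,\ (d,D)=1}\Big(\frac{\Delta_0}d\Big)\,a(\Delta_0n^2/d^2)\,q^n.$$
It is a cusp form of weight $2$. Its level is $D$ if $D$ is odd \cite{Koh}, and $2D$ if $D$ is even \cite{Cip}. (If $D$ and $\Delta_0$ are both even, it is $U_2$ applied to the lift of index $|\Delta_0|/4$.) By (\ref{Up}), it is fixed by $U_p$ for every $p\mid D$.

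If $a\ne0$, one of these lifts is nonzero. So there is a newform $f$ on whose space of oldforms every $U_p$ with $p\mid D$ has the eigenvalue $1$. The nonzero eigenvalues of $U_p$ on that space are the inverse roots of the Euler factor of $f$ at $p$. They have absolute value $\sqrt p$ if $p$ does not divide the level of $f$, and there are none if $p^2$ divides it. Hence $f$ has level $D$, and its $p$th coefficient is $1$ for all $p\mid D$.

The local component of $f$ at each $p\mid D$ is then the Steinberg representation. So the Jacquet--Langlands transfer of $f$ to $B^\times$ is invariant under every such $B_p^\times$. It gives a nonzero holomorphic differential on $\Xs_D$, which is a contradiction.
\end{proof}

\subsection{Arbitrary Genus}

We use the following case of the Andr\'e--Oort theorem \cite{Tsi}. Suppose an irreducible curve in $\Xs_D\times\Xs_D$ dominates both factors and contains infinitely many pairs of CM points. Then it is the image of $\{(z,\gamma z)\mid z\in\h\}$ for some $\gamma\in B^\times$ of positive norm.

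\begin{theorem}\label{InputAll}
For every $D$, there are balanced input forms $F_0,\dots,F_r$ such that the quotients $\omega_{F_i}/\omega_{F_0}$ generate the function field $\Q(\Xs_D)$.
\end{theorem}

\begin{proof}
By Lemma \ref{Span} and Proposition \ref{Serre}, the divisors of balanced forms have finite codimension in the span of the $Z(\Delta)$. Choose a finite set $\Sigma$ of discriminants whose divisors span the quotient, and let $Z(\Sigma)$ be the union of these divisors. For each $\Delta\notin\Sigma$ with $Z(\Delta)\ne\varnothing$, some balanced form then has a differential $\omega_\Delta$ whose poles outside $Z(\Sigma)$ are exactly the points of $Z(\Delta)$.

Fix one of these differentials and call it $\omega$. The quotients $\omega_\Delta/\omega$ are not all constant. Over $\C$ they generate the function field of a curve $\mathcal Y$, and finitely many of them suffice. They are defined over $\Q$, so it is enough to prove that $\Xs_D\to\mathcal Y$ has degree $1$.

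Let $P$ be a CM point, of discriminant $\Delta$, whose fiber meets neither $Z(\Sigma)$ nor the divisor of $\omega$. This excludes only finitely many points. The function $\omega_\Delta/\omega$ has a pole at $P$, and hence at every point of the fiber. So the whole fiber lies in $Z(\Delta)$.

Every irreducible component of $\Xs_D\times_{\mathcal Y}\Xs_D$ therefore contains infinitely many pairs of CM points. It is thus the image of some $\{(z,\gamma z)\}$. The element $\gamma$ fixes the pullback to $\h$ of every function on $\mathcal Y$. The stabilizer of a nonconstant function of this kind is a Fuchsian group containing $\Gamma^*$, so it equals $\Gamma^*$. Hence the diagonal is the only component, and the degree is $1$.
\end{proof}

\section{Singular Moduli}

\subsection{Values of Modular Functions}

Let $F_0,\dots,F_r$ be as in Theorem \ref{InputAll}. The constant $C$ of the product does not appear in any of the following formulas.

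\begin{theorem}\label{MainAll}
Let $D$ be arbitrary, and let $\phi\in\Q(\Xs_D)$. There is a rational function $\mathcal R$ over $\Q$, homogeneous of degree $0$, with the following properties.
\begin{enumerate}
\item[1)] At every CM point $P$, the Laurent expansion of $\phi$ in $\xi$ is
$$\mathcal R\big(S(F_0,P),\dots,S(F_r,P)\big).$$
In particular, if $P$ is not a pole, then $\phi(P)$ is the constant term of this series.
\item[2)] For all but finitely many CM points $P$,
$$\phi(P)=\mathcal R\big(S_1(F_0,P),\dots,S_1(F_r,P)\big).$$
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{InputAll}, we can write $\phi=\mathcal R(\omega_{F_0},\dots,\omega_{F_r})$, where the denominator of $\mathcal R$ does not vanish identically on the curve. Corollary \ref{dlog} gives 1).

For 2), exclude the elliptic points, the poles of the $\omega_{F_i}$, and the zeros of that denominator. At any other CM point, $\xi$ is a local coordinate on $\Xs_D$, and $\omega_{F_i}/d\xi$ takes the value $-S_1(F_i,P)$.
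\end{proof}

\subsection{Coordinate Maps and Minimal Polynomials}

Suppose that $\Xs_D$ has genus $0$. Let $t$ be a coordinate map that takes the values $0,1,\infty$ at rational CM points $P_0,P_1,P_\infty$. The maps $t_6$ and $t_{10}/2$ of \cite{Err} are of this kind. Each of the three points is the only one of its discriminant. Let $F^0,F^1,F^\infty$ be the corresponding forms from Theorem \ref{InputZero}.

\begin{theorem}\label{MainZero}
Suppose $Z(\Delta)$ has $h\ge1$ points and contains none of $P_0,P_1,P_\infty$.
\begin{enumerate}
\item[1)] For each $P\in Z(\Delta)$, with $e=e(\Delta)$,
$$t(P)=\frac{S_e(F^1-F^\infty,P)}{S_e(F^1-F^0,P)}.$$
\item[2)] Let $e$ be the order of the stabilizer of $P_\infty$. The expansion of $t$ at $P_\infty$ is
$$t(\xi)=\frac{S(F^1-F^\infty,P_\infty)}{S(F^1-F^0,P_\infty)}.$$
For every $l\ge1$, with $\operatorname{CT}$ denoting the constant term in $\xi$,
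$$\sum_{P\in Z(\Delta)}t(P)^l=\frac1e\operatorname{CT}\big[\,t(\xi)^l\,S(F_\Delta-hF^0,P_\infty)\big].$$
\item[3)] In particular, with $e$ as in 2),
$$\sum_{P\in Z(\Delta)}t(P)=\frac{S_e(F_\Delta-hF^0,P_\infty)}{S_e(F^1-F^0,P_\infty)}.$$
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{InputZero},
$$\omega_{F^1-F^\infty}=\frac{dt}{t-1},\qquad\omega_{F^1-F^0}=\frac{dt}{t(t-1)}.$$
The quotient of these differentials is $t$. At $P\in Z(\Delta)$, both vanish to order exactly $e(\Delta)-1$ in $\xi$. Corollary \ref{dlog} now gives 1) and the expansion in 2).

Next, $\omega_{F_\Delta-hF^0}$ is the logarithmic differential of $\prod_P(1-t(P)/t)$. After multiplication by $t^l$, it has residue $t(P)^l$ at each $P\in Z(\Delta)$, and its only other possible pole is $P_\infty$. The residue there is $1/e$ times the residue in $\xi$. The residue theorem and Corollary \ref{dlog} give the power sums.

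For 3), write $1/t=c\,\xi^e+\cdots$ at $P_\infty$, where $c\ne0$. Expanding the logarithm of the same product gives $S_e(F_\Delta-hF^0,P_\infty)=ec\sum_P t(P)$. Likewise, $S_e(F^1-F^0,P_\infty)=ec$.
\end{proof}

Since $Z(\Delta)$ is a Galois orbit, $\prod_P(X-t(P))$ is the minimal polynomial of $t(P)$ over $\Q$. Newton's identities give all of its coefficients from the power sums with $l\le h$. This includes the norm, with its sign. The constants $\kappa_j$ in 2) belong to the single point $P_\infty$ and do not depend on $\Delta$.

\section{An Example: $D=6$}\label{Ex}

We illustrate part 3) of Theorem \ref{MainZero} with $t=1/t_6$. Write $\Po_\Delta$ for a rational CM point of discriminant $\Delta$. Then $P_0=\Po_{-3}$, $P_1=\Po_{-24}$ and $P_\infty=\Po_{-4}$, with stabilizers of orders $6$, $2$ and $4$. In $B=\left(\frac{-1,3}\Q\right)$ we can take $L=\Z^3$ with $Q=x^2-3x_2^2-3x_3^2$. At $P_\infty$, we have $L_+=\Z$ and $L_-=\sqrt3\,\Z[i]$. In this section, $\eta_d$ denotes $\eta(d\tau)$.

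\subsection{The Input Forms}

Let $f_m=q^{-m}+O(q)$ be the form of weight $\frac12$ on $\Gamma_0(12)$ that is the product of $\sum_nq^{n^2}$ and a polynomial in $\eta_4^4\eta_6^2/(\eta_2^2\eta_{12}^4)$. Inducing it to $\rho_L$ as in Section 5 of \cite{Err} gives an input form with polar part $q^{-m}e_0$. Its Borcherds form has divisor $\mathcal D(-4m)$. So $F^0$, $F^1$ and $F_{-40}$ are induced from $3f_3$, $f_6$ and $\frac12f_{10}$.

\subsection{The Constants}

The $e_0$ component of $\theta_4$ is $36\,g(3\tau)$, where $g=\eta_1^4\eta_2^2\eta_4^4$. If $F$ is induced from $f=\sum c(m)q^m$, then $\ell_4(G_4(F,1))$ unfolds to a Petersson product with $g(3\tau)$ on $\Gamma_0(12)$. By Stokes' theorem, as in \cite[Proposition 3.5]{BF}, $S_4(F,P_\infty)$ is a fixed nonzero multiple of
$$s(f)=\sum_{m,x\in\Z}c(-m)\,(x^4+6x^2m+m^2)\,\kappa(x^2-m).$$
Here $\sum\kappa(n)q^{-n}$ is any mock modular form of weight $-3$ and level $12$ that has shadow a nonzero multiple of $g(3\tau)$ and has poles only at $\infty$.

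In level $4$, the Poincar\'e series with principal part $q^{-1}$ has shadow proportional to $g$. Its holomorphic part is
$$M=q^{-1}-\tfrac45+2q^2+\tfrac2{27}q^3+\cdots.$$
Indeed, the Kloosterman sums for the coefficient of $q$ vanish by symmetry. This forces $(q\,\frac d{dq})^4M=g\cdot(X^2+4X-24)$, where $X=\eta_1^8/\eta_4^8+8$. The constant term of $M$ is found by pairing with an Eisenstein series, and it plays no role below.

Away from $\infty$, both $M(3\tau)$ and $N=\eta_2\eta_4^2\eta_6^{11}/(\eta_1\eta_3\eta_{12}^{18})$ have a single simple pole, at the cusp $\frac14$. So $3M(3\tau)-aN$ is a suitable mock modular form for exactly one constant $a$. Since $\mathcal D(-8)=0$, we must have $s(f_2)=0$. This reads $162-162a=0$, so $a=1$ and
\begin{align*}
\sum_n\kappa(n)q^{-n}={}&-q^{-6}-q^{-5}-q^{-4}-q^{-2}-2q^{-1}+\tfrac{13}5+8q+7q^2+23q^3\\
&+6q^4+16q^5-9q^6-38q^7-28q^8-\tfrac{952}9q^9-21q^{10}+\cdots.
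\end{align*}

\subsection{$\Delta=-40$}

The forms and the resulting sums are as follows.
\begin{center}
\begin{tabular}{|c|l|c|}
\hline
$m$ & $f_m$ modulo $q^7$ & $s(f_m)$\\
\hline
$2$ & $q^{-2}+4q+6q^3+8q^4+9q^6$ & $0$\\
$3$ & $q^{-3}-3q+6q^2+2q^3+12q^4+15q^5+2q^6$ & $-360$\\
$6$ & $q^{-6}-8q-9q^2+2q^3-44q^4+72q^5+6q^6$ & $2808$\\
$10$ & $q^{-10}-8q+42q^2-96q^3-8q^4-368q^5-675q^6$ & $-23440/9$\\
\hline
\end{tabular}
\end{center}
Theorem \ref{MainZero} gives
$$\frac1{t_6(\Po_{-40})}=\frac{\frac12s(f_{10})-3s(f_3)}{s(f_6)-3s(f_3)}=\frac{-2000/9}{3888}=-\frac{5^3}{3^7}.$$
This agrees with the norms $|t_6(\Po_{-40})|=3^7/5^3$ and $|1-t_6(\Po_{-40})|=2^317^2/5^3$ found in \cite{Err}. The second of these confirms the minus sign, which is absent from the table of rational points in the arXiv version of that paper.

\end{document}
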